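\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{oss}[teo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\pv}{\mathrm{p.v.}\!}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Generic singularities of equilibrium measures]{Generic singularities of equilibrium measures\\ and the finite-gap ansatz}
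\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a transversality theorem for logarithmic equilibrium measures on the line. Take any smooth $m$-parameter family of external fields. After almost any change of the mass and addition of a polynomial of degree $m$, every member has finitely many cuts, and the defects of its singular points add up to at most $m$. The proof rests on a weighted energy identity instead of a comparison principle. It extends to non-convex multi-body and multi-species energies, and shows that they are generically off-critical. We also prove that, for generic smooth initial data, the finite-gap ansatz of Lax and Levermore for the KdV equation holds at every point of space-time.
\end{abstract}

\maketitle

\section{Introduction}

Let $V\colon\R\to\R$ be smooth and confining, meaning that $V(x)/\log|x|\to+\infty$ as $|x|\to\infty$. At the macroscopic scale, the $\beta$-ensemble with potential $V$ is described by the probability measure $\mu_V=\rho\,dx$ that minimizes
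\[
\cE_V(\mu)=-\iint\log|x-y|\,d\mu(x)\,d\mu(y)+2\int V\,d\mu .
\]
For a suitable constant $C_V$, the function $w=V-\log|\cdot|*\mu_V-C_V$ is nonnegative and vanishes on $\supp\mu_V$, see \cite{ST}. One calls $V$ \emph{regular}, or \emph{off-critical}, if the support consists of finitely many intervals (the cuts), $\rho$ is positive inside them and vanishes like a square root at their ends, and $w>0$ elsewhere.

Kuijlaars and McLaughlin \cite{KM} proved that regularity is generic among analytic potentials. Colombo and Figalli \cite{CF} removed analyticity: for $V\in C^{2,\alpha}_{\rm loc}$, the potential $V/s$ is regular for almost every $s>0$. Both proofs use the monotonicity of the solution with respect to the mass.

These results leave two questions open. First, potentials usually come in families, and a family in which the number of cuts changes must contain singular members. Which singularities are unavoidable, and can one at least avoid infinitely many cuts? Second, many log-gases have neither a convex energy nor a comparison principle. Are they still generically off-critical? We answer both questions.

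\subsection*{Families of external fields}
Call $x_0$ a \emph{contact point} if $w(x_0)=\rho(x_0)=0$. By Lemma~\ref{lem:local}, each contact point has one of the following types. We attach to it the \emph{defect} shown on the right.
\[
\begin{array}{lll}
\text{(I)} & \rho=0\text{ and } |w|\asymp|x-x_0|^{2k}\text{ near }x_0,\quad k\ge1, & 2k-1,\\[2pt]
\text{(II)} & w=0\text{ and } \rho\asymp|x-x_0|^{2k}\text{ near }x_0,\quad k\ge1, & 2k-1,\\[2pt]
\text{(III)} & \rho=0\text{ on one side, }\rho\asymp|x-x_0|^{2k+1/2}\text{ on the other},\quad k\ge0,\quad & 2k,\\[2pt]
\text{(flat)} & |w|+\rho=O(|x-x_0|^N)\text{ for every }N, & +\infty.
\end{array}
\]
Types (I)--(III) are those of the analytic theory \cite{DKM,KM}. The defect of $V$ is the sum of the defects of its contact points. It is zero exactly when $V$ is regular. When it is finite, there are finitely many cuts.

\begin{teo}\label{teo:families}
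Let $m\ge0$, and let $(t,x)\mapsto V_t(x)$ be a smooth function on $\R^m\times\R$. For $s>0$ and $a\in\R^m$, set
\[
V_t^{s,a}(x)=\frac{V_t(x)+a_1x+\dots+a_mx^m}{s}.
\]
Then the following holds for almost every $(s,a)$.
\begin{itemize}
\item[\textit{i)}] For \emph{every} $t$ such that $V^{s,a}_t$ is confining, its defect is at most $m$. In particular, its equilibrium measure has finitely many cuts.
\item[\textit{ii)}] For $1\le D\le m$, the set of such $t$ with defect at least $D$ has Hausdorff dimension at most $m-D$.
\end{itemize}
\end{teo}

For $m=0$ this is the smooth case of the theorem of \cite{CF}. For $m=1$ the only singularities left are the birth of a cut and the merging of two cuts, that is, types (I) and (II) with $k=1$, and they occur one at a time. For $m=2$ two of these may occur together, or there may be one edge with exponent $5/2$. For polynomial potentials this picture is described in \cite{Ble}, see also \cite{MOR}. We know of no earlier result for smooth families, even on the finiteness of the number of cuts.

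\begin{oss}
The bound $m$ is sharp. Take a potential with $m$ points of type (I), and let $t_l$ add a constant to it near the $l$-th one. After a small perturbation, solve the problem with these $m$ wells removed, and choose $t_l$ so that the minimum of $w$ on the $l$-th well is zero. The resulting defect is at least $m$.

Also, for $m\ge1$ the term $a_mx^m$ cannot be dropped. Indeed, the $m$-parameter family $t_0V-\sum_{1\le l<m}t_lx^l$ undoes all the other perturbations, whatever the defect of $V$.
\end{oss}

\subsection*{Non-convex and discrete models}
Let $J$ be a finite union of disjoint compact intervals $J_h$. We consider measures $0\le\mu\le\sigma\,dx$ on $J$ in one of two cases:
\begin{itemize}
\item \emph{unconstrained}: $\sigma\equiv+\infty$ and $V\in C^\infty(J)$;
\item \emph{constrained}: $\sigma\in L^p(J)$ for some $p>1$, $V\in C(J)$, and in the interior of $J$ both functions are smooth and $\sigma>0$.
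\end{itemize}
Let $(\theta_{gh})$ be a symmetric matrix with positive diagonal, and let $\Phi_t(y)$ be smooth in $(t,y)\in\R^m\times J^r$ and symmetric in $y$. For $f\in C^\infty(J)$, set
\[
\cE_{t,f}(\mu)=-\sum_{g,h}\theta_{gh}\iint_{J_g\times J_h}\log|x-y|\,d\mu\,d\mu+\int_{J^r}\Phi_t\,d\mu^{\otimes r}+2\int(V+f)\,d\mu .
\]
Energies of this form govern the mean-field models of \cite{BGK} and the discrete ensembles of \cite{BGG17,BGG26}. We make no convexity assumption.

The intervals are partitioned into groups, with unions $G_l$. A measure is \emph{admissible} if it has finite energy and $\mu(G_l)=n_l$, where $0<n_l<\int_{G_l}\sigma$ are given. We assume that $n_l$ is not the integral of $\sigma$ over a union of components of $G_l$. An admissible $\mu$ is \emph{stationary} if there are multipliers $c_l$ such that $\cE_{t,f}(\mu)+2\sum c_l\mu(G_l)$ has nonnegative first variation at $\mu$ towards every measure $0\le\mu'\le\sigma\,dx$ of finite energy. All minimizers are stationary.

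Contact points and defects are defined as above, with $w$ given by the first variation, and with the following additions. In the constrained case we count only interior points of $J$, and we include the points where $w=0$ and $\rho=\sigma$, using $\sigma-\rho$ in place of $\rho$. In the unconstrained case an endpoint $x_0$ of $J$ with $w(x_0)=0$ is a contact point too. Unless it is flat, it has type
\[
\text{(IV)}\qquad \rho\asymp|x-x_0|^{k-1/2}\ \ (k\ge0)\qquad\text{or}\qquad w\asymp|x-x_0|^{k}\ \ (k\ge1),
\]
and its defect is $k$. So the usual hard edge has defect zero.

Let $X$ be a Fr\'echet space that embeds continuously in $C^\infty(J)$ and contains all functions that are polynomial on each $J_h$. For instance, $X$ may be $C^\infty(J)$ or a space of analytic functions. Prevalence is understood as in \cite{HSY}. We only use that a Borel set has prevalent complement if it is Lebesgue null in every translate of some finite-dimensional subspace, and that countable intersections of prevalent sets are prevalent.

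\begin{teo}\label{teo:nonconvex}
For all $f$ in a residual and prevalent subset of $X$, and for every $t\in\R^m$, every stationary measure of $\cE_{t,f}$ has defect at most $m$.

Suppose in addition that $m=0$ and $\sigma\equiv+\infty$. Then, for a prevalent set of $f$, the minimizer is unique and off-critical, and the second variation is coercive on signed measures of finite energy that are supported near its support and give zero mass to each $G_l$.
\end{teo}

Uniqueness, off-criticality and local strict convexity are the conditions on the minimizer that are assumed in the all-order expansion of \cite{BGK}. Theorem~\ref{teo:nonconvex} shows that they hold generically, once the domain is restricted to a neighborhood of the support.

\subsection*{The small dispersion limit of KdV}
A classical two-parameter family of equilibrium problems comes from the equation $u_t-6uu_x+\eps^2u_{xxx}=0$. Let the datum $u_0$ be a negative Schwartz function whose only critical point is a nondegenerate minimum, of value $-1$. For $0<\eta<1$, let $x_-(\eta)<x_+(\eta)$ be the solutions of $u_0=-\eta^2$. Set
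\begin{gather*}
\phi(\eta)=\int_{x_-}^{x_+}\frac{\eta\,dy}{\sqrt{-u_0(y)-\eta^2}},\qquad
\theta_+(\eta)=\eta x_++\int_{x_+}^\infty\Big(\eta-\sqrt{\eta^2+u_0(y)}\Big)dy,\\
\mathsf a(\eta;x,t)=x\eta-4t\eta^3-\theta_+(\eta),\qquad
L\psi(\eta)=\frac1\pi\int_0^1\log\Big|\frac{\eta-\xi}{\eta+\xi}\Big|\,\psi(\xi)\,d\xi .
\end{gather*}
In the theory of Lax and Levermore \cite{LL}, the weak limit as $\eps\to0$ is $\frac2\pi\partial_x^2$ of
\begin{equation}\label{eq:LL}
\min_{0\le\psi\le\phi}\ \int_0^1(2\mathsf a-L\psi)\,\psi\,d\eta .
\end{equation}
To pass from \eqref{eq:LL} to the Whitham equations, one assumes the \emph{finite-gap ansatz}: for the minimizer, the set $\{0<\psi<\phi\}$ is a finite union of intervals.

Finiteness is known for analytic fields and constraints \cite{DKM,Kui}, and for monotone data under a sign condition on a high derivative \cite{Gra}. Smoothness alone is not expected to suffice: for the analogous Toda problem, Kuijlaars \cite{Kui} found $C^\infty$ data that develop infinitely many gaps. We show that a single generic parameter restores the ansatz everywhere. For $|b|<b_0=1/\max|(u_0^2)'|$, define a new datum $u_b$, in the same class, by
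\[
u_b\big(y+b\,u_0(y)^2\big)=u_0(y).
\]
The defect of the minimizer of \eqref{eq:LL} is counted over the contact points in $(0,1)$.

\begin{teo}\label{teo:kdv}
For every $u_0$ as above, and for all $b\in(-b_0,b_0)$ outside a set of Hausdorff dimension zero, the minimizer associated with $u_b$ satisfies the finite-gap ansatz and has defect at most $2$ at every $(x,t)\in\R^2$.

For $u_0$ itself, the ansatz holds outside a set of $(x,t)$ of dimension zero, and the defect vanishes outside a set of dimension at most one.
\end{teo}

\subsection{Comments on the proofs and structure of the paper}
A polynomial of degree less than $D$ cannot have $D$ zeros. The three theorems follow from a nonlinear version of this fact, Theorem~\ref{teo:key}: fields of defect at least $D$ form a set that is transversal to the polynomials of degree less than $D$.

Any two equilibrium measures satisfy $(w-\tilde w)(\rho-\tilde\rho)\le0$. We divide this inequality by $\Pi^2$, where $\Pi$ is a polynomial vanishing at the singular points. The main observation is that the resulting quadratic form is still positive definite, for any number of points and any multiplicities. The identity behind this, \eqref{eq:identity}, is a relative of Carleson's formula for the Dirichlet integral \cite{Car}. It needs no information on the cuts, so it also controls flat points, where infinitely many cuts may accumulate. Non-convex interactions are then treated as compact perturbations, following Smale \cite{Sma}.

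The argument is one-dimensional, and it uses more smoothness than \cite{CF}. It says nothing about generic regularity in higher dimensions, for which we refer to \cite{FRS,Hu}.

Section~\ref{sec:setting} states the local facts and Theorem~\ref{teo:key}, which is proved in Section~\ref{sec:key}. Sections~\ref{sec:p1}--\ref{sec:p3} contain the proofs of the three theorems above. The local analysis of contact points is in Appendix~\ref{app:local}, and the ends of the Lax--Levermore interval are treated in Appendix~\ref{app:ends}.

\section{Fields with large defect}\label{sec:setting}

Fix $J$ as above and $R>\operatorname{diam}J$. For a signed measure $\nu$ on $J$, set
\[
U^\nu(x)=\int\log\frac R{|x-y|}\,d\nu(y),\qquad I(\nu)=\int U^\nu d\nu,\qquad
\|\nu\|_*=\sup_{\|\varphi\|_{C^1(J)}\le1}\int\varphi\,d\nu .
\]
The Fourier transform of $\log_+(R/|x|)$ is comparable to $(1+|\xi|)^{-1}$. Hence
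\begin{equation}\label{eq:coercive}
I(\nu)\asymp\|\nu\|_{H^{-1/2}}^2\ge c\|\nu\|_*^2
\end{equation}
when $\nu$ has finite energy. We identify measures with their densities, and we write $\cP_n$ for the polynomials of degree at most $n$, with any fixed norm.

We work in one of two settings.
\begin{itemize}
\item[(U)] $\sigma\equiv+\infty$, $W_*=0$, $O=J$ and $p=3/2$.
\item[(C)] $0\le\sigma\in L^p(J)$ with $1<p<2$, and $W_*\in C(J)$. On an open subset $O$ of the interior of $J$, both functions are smooth and $\sigma>0$.
\end{itemize}
A \emph{field} is a function $W\in W_*+C^\infty(J)$. We denote by $\mu_W$ the unique minimizer of $I(\mu)+2\int W\,d\mu$ among measures $0\le\mu\le\sigma\,dx$ on $J$, with \emph{no mass constraint}. Setting $w=U^{\mu_W}+W$, it is characterized by
\begin{equation}\label{eq:VI}
\int w\,d(\mu'-\mu_W)\ge0\qquad\text{for all competitors $\mu'$ of finite energy.}
\end{equation}
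We only consider contact points in $O$, and we write $\df(W)$ for the sum of their defects. A contact point is \emph{upper} if we are in case (C) and $\rho=\sigma$ there, and \emph{lower} otherwise. The next two lemmas are proved in Appendix~\ref{app:local}.

\begin{lem}\label{lem:local}
The measure $\mu_W$ has a density $\rho\in L^p(J)$, which is locally H\"older continuous in $O\setminus\partial J$. The function $w$ is continuous, $\rho=0$ on $\{w>0\}$, and $\rho=\sigma$ on $\{w<0\}$. Every contact point is flat or has one of the types {\rm(I)--(IV)}. In the latter case it is isolated among contact points.
\end{lem}

Thus, if $\df(W)<\infty$, each compact subset of $O$ contains finitely many contact points. An open interval of $O$ without contact points lies in one of the sets $\{w>0\}$, $\{w<0\}$, $\{0<\rho<\sigma\}$. We call the components of the last set \emph{bands}.

\begin{lem}\label{lem:nearby}
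Let $x_0$ be a contact point of $W$ with defect $1\le\kappa<\infty$, and let $\|W_n-W\|_{C^{2\kappa+6}}\le\delta_n\to0$. Suppose that $W_n$ has a contact point $x_n\to x_0$ of the same type and defect. In case {\rm(C)}, suppose also that $\rho,\rho_n<\sigma$ for all $n$, or that $\rho,\rho_n>0$ for all $n$, on a fixed neighborhood of $x_0$. Then, for large $n$ and on a fixed neighborhood of $x_0$ in $J$,
\[
|w_n-w|\le C\delta_n\big(|x-x_0|+\delta_n\big)^{\kappa},\qquad
|\rho_n-\rho|\le C\delta_n\big(|x-x_0|+\delta_n\big)^{\kappa-1/2}.
\]
\end{lem}

For two fields $W$ and $\tilde W$ we have
\begin{equation}\label{eq:mono}
(w-\tilde w)(\rho-\tilde\rho)\le0\ \text{ a.e.},\qquad
\|\mu_W-\mu_{\tilde W}\|_*\le C\|W-\tilde W\|_{C^1}.
\end{equation}
Indeed, where $w>\tilde w$ we have $w>0$ or $\tilde w<0$, and in both cases $\rho\le\tilde\rho$. The second inequality follows by integrating the first and using \eqref{eq:coercive}.

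The following is our main technical result.

\begin{teo}\label{teo:key}
Let $D,j\ge1$ be integers. The set of fields with $\df(W)\ge D$ is covered by countably many sets $\cS$ with the following properties. The set $\cS-W_*$ is bounded in $C^1(J)$, and there are $C>0$, $k\ge1$ and a map $\xi\colon\cS\to J$ such that
\begin{equation}\label{eq:key}
\|P\|\le C\Big(\|W-\tilde W-P\|_{C^k(J)}+|\xi(W)-\xi(\tilde W)|^j\Big)
\end{equation}
for all $W,\tilde W\in\cS$ and all $P\in\cP_{D-1}$.
\end{teo}

\begin{cor}\label{cor:dim}
Let $W_\tau$, $\tau\in\R^d$, be fields that depend on $\tau$ in a locally Lipschitz way in every $C^k(J)$. Then
\[
\dim_{\mathcal H}\big\{(\tau,P)\in\R^d\times\cP_{D-1}:\ \df(W_\tau+P)\ge D\big\}\le d .
\]
\end{cor}

\begin{proof}
Consider the pairs with $\tau$ in a fixed ball and $W_\tau+P$ in a fixed set $\cS$. By \eqref{eq:key}, any two of them satisfy $\|P-\tilde P\|\le C(|\tau-\tilde\tau|+|\xi-\tilde\xi|^j)$. So these pairs are covered by $O(\eps^{-d-1/j})$ sets of diameter $\eps$. Since $j$ is arbitrary, the result follows.
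\end{proof}

\section{Proof of Theorem~\ref{teo:key}}\label{sec:key}

\subsection{A weighted energy inequality}
Fix finitely many distinct \emph{nodes} $x_l\in J$ and integers $k_l\ge1$ with $\sum k_l=D$. Set $\Pi(x)=\prod_l(x-x_l)^{k_l}$. If $h$ is smooth near the nodes, let $\cI h\in\cP_{D-1}$ be its Hermite interpolant, so that
\[
\cR h=\frac{h-\cI h}{\Pi}
\]
is smooth near the nodes. The integral formula for divided differences gives
\begin{equation}\label{eq:hermite}
\|\cI h\|+\|\cR h\|_{C^1(J)}\le C(J,D)\,\|h\|_{C^{D+1}(J)} .
\end{equation}

\begin{prop}\label{prop:weighted}
Let $\eta\in L^p(J)$ vanish near the nodes, and set $T\eta=\cR U^{\Pi\eta}$. Then
\begin{gather}
\|T\eta\|_{L^\infty(J)}\le C_1\|\eta\|_{L^p},\label{eq:Tbound}\\
\|\eta\|_*^2+\|\cI U^{\Pi\eta}\|^2\le C_2\int\eta\,T\eta\,dx .\label{eq:Tcoercive}
\end{gather}
Here $C_2$ depends only on $J,R,D$. The constant $C_1$ depends also on $p$ and on the least distance between distinct nodes.
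\end{prop}

\begin{proof}
\textbf{Step 1: Boundedness.}
Write $1/\Pi=\sum_l\sum_{n=1}^{k_l}c_{ln}(x-x_l)^{-n}$, and let $h_{ln}$ be the Taylor polynomial of degree $n-1$ of $h$ at $x_l$. Then
\[
\cR h=\sum_{l,n}c_{ln}\frac{h-h_{ln}}{(x-x_l)^n},
\]
because the two sides differ by a rational function without poles that vanishes at infinity. For $h=U^{\Pi\eta}$, the fraction on the right equals
\[
\int K_n\Big(\frac{x-x_l}{y-x_l}\Big)\frac{\Pi(y)}{(y-x_l)^n}\,\eta(y)\,dy,\qquad
K_n(u)=-u^{-n}\Big(\log|1-u|+\sum_{r=1}^{n-1}\frac{u^r}r\Big).
\]
Since $|K_n(u)|\le C(1+\log_+|1-u|^{-1})$, the kernel of $T$ is bounded by $C(1+\log_+|x-y|^{-1})$. This proves \eqref{eq:Tbound}. By approximation, it now suffices to prove \eqref{eq:Tcoercive} when $\eta$, extended by zero, is smooth on $\R$.

\smallskip\noindent
\textbf{Step 2: An identity.}
In the upper half-plane $\C^+$, let
\[
f(z)=\int\log\frac R{z-y}\,\Pi(y)\eta(y)\,dy .
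\]
This function is smooth up to $\R$, where $\re f=U^{\Pi\eta}$ and $\im f'=\pi\Pi\eta$. Write $\cI f=q_1+iq_2$ with real polynomials $q_1,q_2$, so that $q_1=\cI U^{\Pi\eta}$. The function
\[
g=g_1+ig_2=\frac{f-\cI f}{\Pi}
\]
is holomorphic in $\C^+$ and smooth up to $\R$. At infinity, $|g|+|zg'|=O(|z|^{-1}\log|z|)$. On $\R$ we have $g_1=T\eta$ and
\[
\pi\eta=g_2'+\frac{\Pi'}\Pi\, g_2+\frac{q_2'}\Pi .
\]
The functions $\eta$ and $g_2'$ are bounded. So the rational function $q_2'/\Pi$, which vanishes at infinity, has at most simple poles, with residues $-k_lg_2(x_l)$. Therefore
\begin{equation}\label{eq:eta}
\pi\eta=g_2'+\sum_lk_l\,\frac{g_2-g_2(x_l)}{x-x_l}.
\end{equation}
We multiply by $g_1$ and integrate. Green's formula gives $\int_\R g_1g_2'=\iint_{\C^+}|g'|^2$. For the other terms we use Cauchy's formula
\begin{equation}\label{eq:cauchy}
\pv\int_\R\frac{\Psi(x)}{x-x_l}\,dx=i\pi\Psi(x_l)
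\end{equation}
with $\Psi=g\,(g-2ig_2(x_l))$. Since $\im\Psi=2g_1(g_2-g_2(x_l))$ and $\Psi(x_l)=|g(x_l)|^2$, we obtain
\begin{equation}\label{eq:identity}
\pi\int\eta\,T\eta\,dx=\iint_{\C^+}|g'|^2+\frac\pi2\sum_lk_l\,|g(x_l)|^2=:B^2 .
\end{equation}

\smallskip\noindent
\textbf{Step 3: Coercivity.}
Let $c=g(i)$. Mapping $\C^+$ to the disc, we see that
\begin{equation}\label{eq:trace}
\int_\R\frac{|g-c|^2}{1+x^2}\,dx\le CB^2,\qquad g=c+O(B)\ \text{ locally uniformly in }\C^+.
\end{equation}
Let $\omega_l(x)=(1+(x-x_l)^2)^{-1}$. By residues,
\[
\pv\int_\R\frac{g_2-\im c}{x-x_l}\,\omega_l\,dx=\pi\re\big(g(x_l)-g(x_l+i)\big)=-\pi\re c+O(B).
\]
Now let $\|\varphi\|_{C^1(\R)}\le1$, with support in a fixed bounded open interval containing $J$. Then $|\varphi-\varphi(x_l)\omega_l|\le C|x-x_l|/(1+x^2)$. Testing \eqref{eq:eta} with $\varphi$, and using \eqref{eq:trace} and $g_2(x_l)=O(B)$, we get
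\begin{equation}\label{eq:test}
\pi\int\varphi\,\eta=\sum_lk_l\Big(\im c\ \,\pv\int\frac{\varphi(x)}{x-x_l}\,dx-\pi\varphi(x_l)\re c\Big)+O(B).
\end{equation}
Taking a fixed nonzero $\varphi\ge0$ supported to the right of $J$ gives $\im c=O(B)$. Next, integrating \eqref{eq:eta} and using \eqref{eq:cauchy} with $\Psi=g$, we find $\int\eta=\sum k_lg_1(x_l)=O(B)$. So taking $\varphi$ equal to a positive constant on $J$ gives $\re c=O(B)$.

Now \eqref{eq:test} shows that $\|\eta\|_*\le CB$. On a fixed closed disc in $\C^+$ we then have $|f|\le C\|\eta\|_*\le CB$ and $|g|\le CB$. Hence the polynomial $\cI f=f-\Pi g$ has norm at most $CB$, and so does $q_1$.
\end{proof}

We will apply this to differences of solutions. These vanish at the nodes only approximately, so we first truncate them.

\begin{cor}\label{cor:weighted}
Let $\nu\in L^p(J)$, $h\in C^\infty(J)$ and $v=U^\nu+h$, and suppose that $v\nu\le0$ a.e. Given $\delta>0$, write $\nu=\nu'+\nu''$, where $\nu''$ is the restriction of $\nu$ to the $\delta$-neighborhood of the nodes. Set
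\[
\eta=\frac{\nu'}\Pi,\qquad q=\cI(U^{\nu'}+h),\qquad e=\int\eta\,\frac{U^{\nu''}+q}{\Pi}\,dx .
\]
Then
\begin{equation}\label{eq:split}
U^{\nu''}+q=v-\Pi\,(T\eta+\cR h)\qquad\text{on }J,
\end{equation}
and, for all $P\in\cP_{D-1}$,
\begin{equation}\label{eq:Pbound}
\|P\|\le C(J,R,D)\big(\|h-P\|_{C^{D+1}}+\|q\|+|e|^{1/2}\big).
\end{equation}
\end{cor}

\begin{proof}
Formula \eqref{eq:split} follows from the definitions. Multiply it by $\nu'/\Pi^2$ and integrate. Since $v\nu'\le0$,
\[
\int\eta\,T\eta\le\|\cR h\|_{C^1}\|\eta\|_*+|e| .
\]
By \eqref{eq:Tcoercive}, $\|\cI U^{\nu'}\|\le C(\|\cR h\|_{C^1}+|e|^{1/2})$. Now $\cR h=\cR(h-P)$ and $P=q-\cI U^{\nu'}-\cI(h-P)$, so \eqref{eq:Pbound} follows from \eqref{eq:hermite}.
\end{proof}

\subsection{The covering}
\begin{proof}[Proof of Theorem~\ref{teo:key}]
\textbf{Step 1: Fields with a flat point.}
Let $N=2jD$. For an integer $M\ge1$, consider the fields with $\|W-W_*\|_{C^{D+1}}+\|\rho\|_{L^p}\le M$ for which there is a point $\xi=\xi(W)\in J$ such that
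\[
|w|+\rho\le M|x-\xi|^N\qquad\text{on }J\cap(\xi-1/M,\xi+1/M).
\]
Consider also the analogous sets with $\sigma-\rho$ in place of $\rho$ in this inequality. These countably many sets contain all fields with a flat point. Fix $\delta_0<1/(4M)$ smaller than half the length of each component of $J$. Split each set into finitely many pieces $\cS$ on which $\xi$ oscillates by less than $\delta_0$.

Let $W,\tilde W\in\cS$ and $|\xi-\tilde\xi|<\delta<\delta_0$. By \eqref{eq:mono}, we may apply Corollary~\ref{cor:weighted} with
\[
\Pi=(x-\xi)^D,\qquad h=W-\tilde W,\qquad \nu=\rho-\tilde\rho,\qquad v=w-\tilde w .
\]
For $|x-\xi|\le1/(2M)$ we have $|v|+|\nu|\le C(|x-\xi|+\delta)^N$. Since $N\ge2D$, this gives
\[
\|\eta\|_{L^p}+\|\eta/\Pi\|_{L^1}\le C,\qquad \|U^{\nu''}\|_{L^\infty(J)}\le C\delta^N,
\]
with constants depending only on $\cS$. By \eqref{eq:split} and \eqref{eq:Tbound}, $|q|\le C\delta^{2jD}$ on an interval of length $\delta^{2j}$ with endpoint $\xi$. As $\deg q<D$, it follows that $\|q\|\le C\delta^{2j}$, and then $|e|\le C\delta^{2j}$. Inserting this in \eqref{eq:Pbound} and letting $\delta\downarrow|\xi-\tilde\xi|$, we obtain \eqref{eq:key}.

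\smallskip\noindent
\textbf{Step 2: Fields without flat points.}
If such a field has $\df(W)\ge D$, we can mark finitely many of its contact points $x_l$, with defects $\kappa_l\ge1$, so that $\sum\kappa_l\ge D$. Marking as few as possible, we can choose integers $1\le k_l\le\kappa_l$ with $\sum k_l=D$.

We sort the marked fields into countably many classes. Within a class, the number of points, their types, their defects and the $k_l$ are fixed. In case (C) we also fix, for each $l$, an open interval with rational endpoints containing $x_l$, and one of the inequalities $\rho<\sigma$ or $\rho>0$ that holds on it. Fix a class and let $k=2\sum\kappa_l+6$. The distance $\|W-\tilde W\|_{C^k}+\sum|x_l-\tilde x_l|$ makes the class a separable metric space.

We claim that for each $W$ in the class there is $M$ such that
\begin{equation}\label{eq:pointwise}
\|P\|_{C^k}\le M\|\tilde W-W-P\|_{C^k}\qquad\forall\,P\in\cP_{D-1}
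\end{equation}
for every $\tilde W$ in the class at distance less than $1/M$ from $W$. The claim finishes the proof. Indeed, for each integer $M$, the set of those $W$ for which it holds is a countable union of sets of diameter less than $1/M$. On each of them \eqref{eq:key} holds with $\xi$ constant.

\smallskip\noindent
\textbf{Step 3: Proof of \eqref{eq:pointwise}.}
Suppose that the claim fails. Then there are $W_n\to W$ in the class, with $\delta_n=\|W_n-W\|_{C^k}>0$, and $P_n\in\cP_{D-1}$, such that $h_n=(W_n-W)/\delta_n$ satisfies
\[
\|h_n-P_n\|_{C^k}\to0,\qquad \|P_n\|_{C^k}\to1 .
\]
Apply Corollary~\ref{cor:weighted} to $h_n$, $\nu_n=(\rho_n-\rho)/\delta_n$ and $v_n=(w_n-w)/\delta_n$, with $\delta=\delta_n$. As nodes we take the marked points of $W$, with multiplicities $k_l$. By \eqref{eq:Pbound}, we reach a contradiction if we show that $q_n\to0$ and $e_n\to0$.

Let $d(x)$ be the distance from $x$ to the nodes. By \eqref{eq:mono}, $\|\nu_n\|_*\le C$. By Lemma~\ref{lem:nearby}, near $x_l$ we have
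\[
|v_n|\le C(d+\delta_n)^{k_l},\qquad|\nu_n|\le C(d+\delta_n)^{k_l-1/2}.
\]
Hence $|\eta_n|\le Cd^{-1/2}$ near the nodes. Also, $U^{\nu_n''}\to0$ uniformly on $J$, and smoothly away from the nodes.

Let $\chi$ be a fixed cutoff, equal to $1$ near the nodes and supported where these bounds hold. Since $p<2$, \eqref{eq:Tbound} shows that $T(\chi\eta_n)$ is bounded. The potentials $U^{(1-\chi)\nu_n}$ are bounded in every $C^r$ near the nodes. So $T\eta_n$ is bounded, uniformly in $n$, on a neighborhood $\Omega$ of the nodes in $J$.

By \eqref{eq:split}, $|q_n|\le C|\Pi|+o(1)$ on $\Omega$. Thus $q_n$ is bounded in $\cP_{D-1}$, and each of its limit points is divisible by $\Pi$. Therefore $q_n\to0$.

It follows that $(U^{\nu_n''}+q_n)/\Pi\to0$ smoothly away from the nodes. By \eqref{eq:split} again, this function is uniformly bounded on $\Omega\cap\{d\ge\delta_n\}$. Split the integral defining $e_n$ with a cutoff supported in $\Omega$ and equal to $1$ near the nodes. The inner part tends to zero by dominated convergence, and the outer part tends to zero because $\|\nu_n\|_*\le C$. Hence $e_n\to0$.
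\end{proof}

\section{Proof of Theorem~\ref{teo:families}}\label{sec:p1}

Suppose that $V_t^{s,a}$ is confining, and let $\mu$ be its equilibrium measure. The set $\{w=0\}$ is compact, so it lies in the interior of $J=[-n,n]$ for some integer $n$. By \eqref{eq:VI}, in the setting (U) we have
\[
s\mu=\mu_{V_t+P},\qquad P=a_0+a_1x+\dots+a_mx^m,
\]
for a suitable constant $a_0$, and the defect of $V^{s,a}_t$ equals $\df(V_t+P)$. It suffices to treat each $n$ separately.

For $1\le D\le m+1$, let
\[
Z_D=\big\{(t,P)\in\R^m\times\cP_m:\ \df(V_t+P)\ge D\big\}.
\]
Corollary~\ref{cor:dim}, with $\tau=(t,a_D,\dots,a_m)$, gives $\dim_{\mathcal H}Z_D\le2m+1-D$. By \eqref{eq:mono}, the map
\[
\Lambda(t,P)=\big(\mu_{V_t+P}(J),a_1,\dots,a_m\big)\in\R^{m+1}
\]
is locally Lipschitz. For given $(s,a)$, the parameters $t$ with defect at least $D$ lie in the projection of $Z_D\cap\Lambda^{-1}(s,a)$.

The set $\Lambda(Z_{m+1})$ has dimension at most $m$, so it is Lebesgue null. This proves \textit{i)}. If $D\le m$, Eilenberg's inequality \cite[2.10.25]{Fed} shows that $Z_D\cap\Lambda^{-1}(s,a)$ has dimension at most $m-D$ for almost every $(s,a)$. This proves \textit{ii)}.\qed

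\section{Proof of Theorem~\ref{teo:nonconvex}}\label{sec:p2}

Let $\vartheta$ be the function equal to $\theta_{hh}$ on $J_h$. In the constrained case we use (C), with $W_*=V/\vartheta$ and $O$ the interior of $J$. Let $E_N$ be the space of functions that are polynomials of degree at most $N$ on each $J_h$.

\smallskip\noindent
\textbf{Step 1: Removing the mass constraints.}
Call a map $K(t,\mu)\in C^\infty(J)$ \emph{smoothing} if, for every $k$,
\[
\|K(t,\mu)-K(\tilde t,\tilde\mu)\|_{C^k}\le C\big(|t-\tilde t|+\|\mu-\tilde\mu\|_*\big)
\]
on every set where $|t|$ and the total variation of $\mu$ are bounded. Integrals of smooth kernels against tensor powers of $\mu$ are smoothing.

Let $\mu$ be stationary, with multipliers $c_l$. Divide the first variation on each $J_h$ by $2\theta_{hh}$, and note that $\log|x-y|$ is smooth on $J_g\times J_h$ for $g\ne h$. By \eqref{eq:VI}, $\mu=\mu_W$ with
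\[
W=\vartheta^{-1}\Big(V+f+\sum_lc_l\mathbf 1_{G_l}\Big)+K_0(t,\mu),
\]
where $K_0$ is a fixed smoothing map.

By the continuity of $\rho$ and the assumption on $n_l$, each $G_l$ contains a band. From a fixed countable family of bump functions, choose $\psi_l$ supported in such a band with $\int\psi_l=1$. For a large integer $M$, the measure
\[
\hat\mu=\mu+\frac1M\sum_lc_l\psi_l
\]
has density strictly between $0$ and $\sigma$ on each $\supp\psi_l$. Since $w=0$ there, \eqref{eq:VI} shows that $\hat\mu=\mu_{\hat W}$ for $\hat W=W-\frac1M\sum c_lU^{\psi_l}$. The function $w$ is unchanged, and $\df(\hat W)=\df(W)$.

Now $c_l=M(\hat\mu(G_l)-n_l)$. So both $c_l$ and $\mu$ are affine functions of $\hat\mu$, and they are Lipschitz for $\|\cdot\|_*$. Hence $\hat W$ solves
\begin{equation}\label{eq:fixed}
W=\vartheta^{-1}(V+f)+K(t,\mu_W)
\end{equation}
for some $K$ in a countable family of smoothing maps.

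\smallskip\noindent
\textbf{Step 2: The exceptional set.}
Fix $K$, an integer $M$, and a set $\cS$ given by Theorem~\ref{teo:key} with $D=m+1$ and $j=2$. Let $\bar\cS$ be the closure of $\{(W,\xi(W)):W\in\cS\}$, where fields carry the $C^\infty$ topology. Estimate \eqref{eq:key} remains true on $\bar\cS$. Let $Y$ be the set of $f\in X$ for which \eqref{eq:fixed} holds with some $(W,\xi)\in\bar\cS$ and $|t|\le M$. By Step 1, countably many such sets cover all $f$ that admit a stationary measure of defect larger than $m$.

The set $Y$ is closed. Indeed, let $f_n\to f$ with $f_n\in Y$. The masses of $\mu_{W_n}$ are bounded, so $K(t_n,\mu_{W_n})$ is bounded in every $C^k$. A subsequence of $(W_n,\xi_n,t_n)$ therefore converges, and \eqref{eq:fixed} passes to the limit by \eqref{eq:mono}.

We claim that, for large $N$, the set $Y$ is Lebesgue null in every translate of $E_N$. Let $k$ be as in \eqref{eq:key}, and let $\pi_N$ be the orthogonal projection onto $E_N$ in $H^{k+1}(J)$. By compactness,
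\[
\|h-\pi_Nh\|_{C^k}\le\eps_N\|h\|_{C^{k+2}},\qquad\eps_N\to0 .
\]
Take $f,\tilde f\in Y$ with $f-\tilde f\in E_N$, and set $\Delta=W-\tilde W$. Since $\vartheta^{-1}E_N=E_N$, \eqref{eq:fixed} and \eqref{eq:mono} give
\[
\|\Delta-\pi_N\Delta\|_{C^k}\le C\eps_N\big(|t-\tilde t|+\|\Delta\|_{C^k}\big).
\]
On the other hand, \eqref{eq:key} gives $\|\Delta\|_{C^k}\le C(\dist_{C^k}(\Delta,\cP_m)+|\xi-\tilde\xi|^2)$. These constants do not depend on $N$. For large $N\ge m$ we can absorb the term $\eps_N\|\Delta\|_{C^k}$, and using \eqref{eq:fixed} once more we find
\[
\|f-\tilde f\|_{C^k}\le C\Big(\dist_{C^k}(\pi_N\Delta,\cP_m)+|t-\tilde t|+|\xi-\tilde\xi|^2\Big).
\]
So in a translate of $E_N$, a point of $Y$ is determined by the class of $\pi_N(W-W_*)$ in $E_N/\cP_m$, by $t$, and by $\xi$. Covering as in Corollary~\ref{cor:dim}, this part of $Y$ has dimension at most
\[
(\dim E_N-m-1)+m+\tfrac12<\dim E_N .
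\]
The claim follows. Thus $Y$ is nowhere dense and has prevalent complement, which proves the first statement.

\smallskip\noindent
\textbf{Step 3: Uniqueness and strict convexity.}
Let $m=0$ and $\sigma\equiv+\infty$. The minimum $\mathcal F(f)$ of $\cE_f$ over admissible measures is concave and continuous in $f$. By Alexandrov's theorem on the translates of $E_N$, for a prevalent set of $f$ and for every $N$ there is $C_N$ such that
\[
\mathcal F(f+e)+\mathcal F(f-e)-2\mathcal F(f)\ge-C_N\|e\|^2\qquad\text{for }e\in E_N,\ \|e\|\le1 .
\]
This condition is Borel in $f$. Fix such an $f$ for which the first statement also holds, and let $\mu$ be a minimizer. It has defect zero.

Since $\mathcal F(f-e)\le\mathcal F(f)-2\int e\,d\mu$, every admissible $\mu'$ satisfies
\[
\cE_f(\mu')\ge\mathcal F(f+e)-2\int e\,d\mu'\ge\mathcal F(f)-2\int e\,d(\mu'-\mu)-C_N\|e\|^2 .
\]
Let $|\nu|_N$ be the norm of $\nu$ as a linear form on $E_N$. Optimizing in $e$, we find $c_N>0$ such that
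\begin{equation}\label{eq:growth}
\cE_f(\mu')\ge\cE_f(\mu)+c_N|\mu'-\mu|_N^2 .
\end{equation}
As $N$ is arbitrary, the minimizer is unique.

The quadratic term in the expansion of $\cE_f$ at $\mu$ has the form
\[
\cQ(\nu)=\sum_h\theta_{hh}I(\nu|_{J_h})+\iint S\,d\nu\,d\nu,\qquad S\in C^\infty(J^2).
\]
Let $\nu$ be smooth and compactly supported in the bands, with $\nu(G_l)=0$. Taking $\mu'=\mu+\eps\nu$ in \eqref{eq:growth} gives $\cQ(\nu)\ge c_N|\nu|_N^2$. Since $\supp\mu$ is the closure of finitely many bands, this extends by density to all $\nu\in H^{-1/2}(\R)$ that are supported in $\supp\mu$ and have zero mass on each $G_l$.

Suppose that $\cQ$ is coercive on no neighborhood of $\supp\mu$. Then there are $\nu_n$, supported in shrinking neighborhoods, with $\nu_n(G_l)=0$, $I(\nu_n)=1$ and $\limsup\cQ(\nu_n)\le0$. Let $\nu$ be a weak limit point in $H^{-1/2}$. The term with $S$ is weakly continuous, while the other term is coercive and weakly lower semicontinuous. Hence $\nu\ne0$ and $\cQ(\nu)\le0$. This contradicts $\cQ(\nu)\ge c_N|\nu|_N^2$ for large $N$.\qed

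\section{Proof of Theorem~\ref{teo:kdv}}\label{sec:p3}

After a translation, the minimum of $u_0$ is at the origin. Set $\alpha(y)=\sqrt{-u_0(y)}$ and
\[
\varkappa_\alpha(\eta)=\frac{\eta}{\sqrt{\alpha^2-\eta^2}}\,\mathbf 1_{\{\eta<\alpha\}} .
\]
For any density $\psi$, the function $-\pi L\psi$ is the Green potential of $\psi$ in the half-plane $\{\re z>0\}$. The function $\re(z-\sqrt{z^2-\alpha^2})$ is harmonic there away from $(0,\alpha]$, vanishes on the imaginary axis and at infinity, and has vertical derivative $-\varkappa_\alpha$ on the upper side of the slit. Therefore
\begin{equation}\label{eq:abel}
-L\varkappa_\alpha=\eta-\sqrt{(\eta^2-\alpha^2)_+}\,.
\end{equation}
We also have
\begin{equation}\label{eq:data}
\phi=\int_\R\varkappa_{\alpha(y)}\,dy,\qquad
\theta_+=\int_0^\infty\Big(\eta-\sqrt{(\eta^2-\alpha(y)^2)_+}\Big)dy .
\end{equation}
Since $\|\varkappa_\alpha\|_{L^{3/2}}=C\alpha^{2/3}$, we get $\phi\in L^{3/2}(0,1)$. Taking $\alpha$ as the integration variable on each half-line shows that $\phi$ and $\theta_+$ are smooth on $(0,1)$. Moreover $\phi>0$ there, $\theta_+\in C([0,1])$, and $\theta_+(0)=0$.

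\smallskip\noindent
\textbf{Step 1: The effect of $b$.}
In the integrals for $u_b$, substitute $y+b\alpha(y)^4$ for the integration variable. In $\phi$, the new terms coming from the two half-lines cancel, so $\phi$ does not depend on $b$. The minimum of $u_b$ is at $b$, so $\theta_+$ increases by
\[
b\eta-b\int_0^1\Big(\eta-\sqrt{(\eta^2-\alpha^2)_+}\Big)4\alpha^3\,d\alpha=\frac8{15}\,b\,\eta^5 .
\]
Thus the field associated with $u_b$ is $\mathsf a=x\eta-4t\eta^3-\frac8{15}b\eta^5-\theta_+$.

\smallskip\noindent
\textbf{Step 2: The defect.}
The minimizer $\psi$ of \eqref{eq:LL} equals $0$ where $\mathsf a-L\psi>0$, and equals $\phi$ where $\mathsf a-L\psi<0$. Extend $\psi$ and $\theta_+$ to $J=[-1,1]$ as odd functions, so that $U^\psi=-\pi L\psi$. Use the setting (C) with
\[
\sigma=\phi(|\cdot|),\qquad O=(-1,0)\cup(0,1),\qquad W_*=-\pi\theta_+-U^{\sigma\mathbf 1_{(-1,0)}} .
\]
By \eqref{eq:VI}, $\psi+\sigma\mathbf 1_{(-1,0)}$ is the density of $\mu_{W_*+P}$, where
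\[
P=\pi\Big(x\eta-4t\eta^3-\frac8{15}b\eta^5\Big).
\]
By symmetry, $\df(W_*+P)$ is twice the defect of $\psi$.

We now apply Corollary~\ref{cor:dim} three times. With $D=6$ and $d=0$, the set of $(x,t,b)$ for which $\psi$ has defect at least $3$ has dimension zero. Hence so does its projection to the $b$-axis. With $b=0$, $D=4$ and $d=0$, the set of $(x,t)$ with defect at least $2$ has dimension zero. With $b=0$, $D=2$ and $\tau=t$, the set of $(x,t)$ with positive defect has dimension at most one.

\smallskip\noindent
\textbf{Step 3: The number of bands.}
If the defect is finite, Lemma~\ref{lem:local} shows that contact points can accumulate only at $0$ or $1$. Lemma~\ref{lem:ends} excludes this for every datum and every $(x,t)$. So finite defect implies the finite-gap ansatz.\qed

\appendix

\section{Local structure at contact points}\label{app:local}

We use one regularity result from \cite[Appendices B and C]{CF}. Suppose that, on an open interval, $0\le\rho\le1$ and $w=U^\rho+W$ with $W\in C^{1,1}_{\rm loc}$, and that $\rho=0$ on $\{w>0\}$ and $\rho=1$ on $\{w<0\}$. Then $\rho$ is locally $C^{1/2}$ on that interval. The rest is a localized form of the quadratic equation for the Stieltjes transform used in \cite{DKM}.

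\begin{proof}[Proof of Lemma~\ref{lem:local}]
\textbf{Step 1: Reduction to one constraint.}
In case (C) we have $\rho\in L^p$, so $w$ is continuous, and the sign conditions follow from \eqref{eq:VI}. Near a point of $O$, take a primitive $\Sigma$ of $\sigma$ as a new variable. The constraint becomes $1$. The kernel changes by the smooth function $\log\frac{\Sigma(x)-\Sigma(y)}{x-y}$, and the distant part of the measure has a smooth potential. The quoted result shows that $\rho$ is locally H\"older continuous in $O$.

Thus, near each $x_0\in O$, we have $\rho<\sigma$ or $\rho>0$. The symmetry $(\rho,w,W)\mapsto(\sigma-\rho,-w,-W-U^\sigma)$ exchanges these two cases, and it exchanges upper and lower points. So we assume the first.

\smallskip\noindent
\textbf{Step 2: A quadratic equation.}
Write $\mu=\mu_W$. If $x_0$ is an interior point, let $A\equiv1$. If it is an endpoint, let $A(x)=x-x_0$ and extend $W$ smoothly beyond it. Let $\chi$ be a cutoff with small support, equal to $1$ near $x_0$.

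For a smooth vector field $\Xi$ that is a multiple of $\chi A$, the push-forward of $\mu$ by $\mathrm{id}+\eps\Xi$ is a competitor for small $|\eps|$. Hence
\[
\iint\frac{\Xi(y)-\Xi(y')}{y-y'}\,d\mu\,d\mu=2\int\Xi\,W'\,d\mu .
\]
Take $\Xi(y)=\chi(y)A(y)/(z-y)$ with $z\in\C^+$, and set
\[
G(z)=\int\frac{d\mu(y)}{z-y},\qquad\beta=\chi AW',\qquad\zeta_z(y)=\frac{(1-\chi(y))A(y)}{z-y}.
\]
We get
\[
A(z)G(z)^2=2\int\frac{\beta(y)}{z-y}\,d\mu(y)+H(z),\qquad
H(z)=\iint\frac{\zeta_z(y)-\zeta_z(y')}{y-y'}\,d\mu\,d\mu,
\]
where $H$ is holomorphic near $x_0$. The integral of $\beta$ equals $\beta(\re z)G(z)+O(1)$, so $|G|\le C|A|^{-1/2}$ near $x_0$. By Stieltjes inversion, $\mu$ has a density $\rho\le C|A|^{-1/2}$ there. In case (U) this gives $\rho\in L^{3/2}(J)$. The continuity of $w$ and the conditions $w\ge0$, $w\rho=0$ follow.

Let $F=W'-G(\cdot+i0)=w'+i\pi\rho$. Taking boundary values, we find $AF^2=Q$ near $x_0$, where
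\begin{equation}\label{eq:Q}
Q(x)=A(x)W'(x)^2+H(x)-2\int\frac{\beta(x)-\beta(y)}{x-y}\,d\mu(y)
\end{equation}
is real and smooth. Therefore
\[
\pi\rho=\sqrt{(Q/A)_-}\,,\qquad|w'|=\sqrt{(Q/A)_+}\,.
\]
This gives the H\"older continuity of $\rho$. On an interval where $Q/A>0$, the function $w$ is smooth and strictly monotone. Since $w\ge0$ on $J$ near $x_0$, every interior contact point near $x_0$ is a zero of $Q$.

\smallskip\noindent
\textbf{Step 3: Classification.}
Let $x_0$ be a contact point. If $Q$ vanishes to infinite order at $x_0$, then $x_0$ is flat. Otherwise $Q=(x-x_0)^\ell\gamma$ with $\gamma(x_0)\ne0$, and $x_0$ is isolated among contact points.

We use the following standard fact \cite[Theorem 8.1.6]{Hor}. Boundary values of holomorphic functions from $\C^+$ and from $\C^-$ have disjoint wave front sets. So a function that has both forms, up to smooth factors and summands, is smooth. For an interior point there are three cases.

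\smallskip\noindent
$\bullet$ $Q>0$ on both sides. Then $\rho=0$ near $x_0$, so $w$ is smooth and nonnegative. It vanishes to an even order $2k$, and $\ell=4k-2$. This is type (I).

\smallskip\noindent
$\bullet$ $Q<0$ on both sides. Then $w=0$ and $F=-\bar F$ near $x_0$, so $\rho$ is smooth. It vanishes to an even order $2k$, and $\ell=4k$. This is type (II).

\smallskip\noindent
$\bullet$ $\ell$ is odd. After a reflection, $F=\sqrt\gamma\,|x-x_0|^{\ell/2}$ on the right and $F=i\sqrt\gamma\,|x-x_0|^{\ell/2}$ on the left. If $\ell\equiv3\pmod4$, then $F=\sqrt\gamma\,(x-x_0-i0)^{\ell/2}$. This would make $F$ smooth, which it is not. So $\ell=4k+1$, and this is type (III).

\smallskip
Finally, let $x_0$ be an endpoint. Then $Q/A\ge0$ outside $J$. If $\ell=2k$, we have $Q/A<0$ inside $J$ and $\rho\asymp|x-x_0|^{k-1/2}$. If $\ell=2k-1$, we have $\rho=0$ and $w\asymp|x-x_0|^k$. This is type (IV).
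\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:nearby}]
We may assume that the points are lower. The hypothesis allows us to use the same cutoff $\chi$ for $W$ and for all $W_n$. The order $\ell$ is determined by the type and the defect, and $\ell\le2\kappa+2$. By \eqref{eq:Q} and \eqref{eq:mono},
\[
\|Q_n-Q\|_{C^{\ell+1}}\le C\|W_n-W\|_{C^{\ell+4}}\le C\delta_n\qquad\text{near }x_0\text{ in }J.
\]
The function $Q^{(\ell-1)}$ has a simple zero at $x_0$, and $Q_n^{(\ell-1)}(x_n)=0$. Hence $|x_n-x_0|\le C\delta_n$. By Taylor's formula, $Q_n=(x-x_n)^\ell\gamma_n$ with $|\gamma_n-\gamma|\le C\delta_n$.

Suppose that $x_0$ is an interior point. Then $F_n=\sqrt{|\gamma_n|}\,\Theta(x-x_n)$ and $F=\sqrt{|\gamma|}\,\Theta(x-x_0)$, for one function $\Theta$ that is positively homogeneous of degree $\ell/2\ge1$. Using also $w_n(x_n)=w(x_0)=0$, we get
\[
|F_n-F|\le C\delta_n\big(|x-x_0|+\delta_n\big)^{\ell/2-1},\qquad
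|w_n-w|\le C\delta_n\big(|x-x_0|+\delta_n\big)^{\ell/2}.
\]
For types (II) and (III) we have $\ell/2\ge\kappa+1/2$. For type (I) we have $\ell/2=\kappa$ and $\rho_n=\rho=0$ near $x_0$. In each case the estimates follow.

At an endpoint, $x_n=x_0$ for large $n$, and $|F_n-F|\le C\delta_n|x-x_0|^{(\ell-1)/2}$. Either $\ell=2\kappa$, or $\ell=2\kappa-1$ and $\rho_n=\rho=0$ near $x_0$. The estimates follow again.
\end{proof}

\section{The ends of the Lax--Levermore interval}\label{app:ends}

\begin{lem}\label{lem:ends}
For every datum as in Theorem~\ref{teo:kdv} and every $(x,t)$, the minimizer of \eqref{eq:LL} has no contact points near $0$ or near $1$.
\end{lem}

\begin{proof}
We keep the notation of Section~\ref{sec:p3}.

\smallskip\noindent
\textbf{Step 1: The end $\eta=0$.}
At $t=0$ the minimizer is $\psi^x=\int_x^\infty\varkappa_{\alpha(y)}\,dy$, as in \cite{LL}. Indeed, \eqref{eq:abel} and \eqref{eq:data} give
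\[
\mathsf a(\eta;x,0)-L\psi^x(\eta)=\int_0^x\sqrt{(\eta^2-\alpha(y)^2)_+}\,dy .
\]
This is positive only where $\psi^x=0$, and negative only where $\psi^x=\phi$. Note that $0<\psi^x<\phi$ on $(0,\alpha(x))$.

Next, suppose that two fields satisfy $\tilde{\mathsf a}-\mathsf a=-L\varkappa$, where $0\le\varkappa\in L^{3/2}$ is smooth on $(0,1)$. We claim that $\tilde\psi\le\psi$. Consider the Green potential $v=-L(\varkappa+\tilde\psi-\psi)$. By \eqref{eq:mono}, $v(\tilde\psi-\psi)\le0$ on $(0,1)$. So $v$ is superharmonic on $\{v<0\}$, and hence $v\ge0$ in the half-plane. Where $v>0$ the claim follows at once. At a zero of $v$ in $(0,1)$, the vertical derivative $\psi-\tilde\psi-\varkappa$ is nonnegative, and the claim holds there too.

Integrating \eqref{eq:abel} against $2\alpha\,d\alpha$ on $(0,1)$, and using $L\varkappa_1=-\eta$, gives
\[
x\eta-4t\eta^3=-L\big[\big(x+6t(1-2\eta^2)\big)\varkappa_1\big].
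\]
By the claim, $\psi^{x+6|t|}\le\psi(\cdot;x,t)\le\psi^{x-6|t|}$. Thus $0<\psi<\phi$ near $0$.

\smallskip\noindent
\textbf{Step 2: Normal form at $\eta=1$.}
By the Morse lemma, there is a smooth increasing change of variable $y=Y(\zeta)$ near $0$ such that $1+u_0=\zeta^2$. With $E=1-\eta^2$,
\[
\phi=\eta\int_{-1}^1\frac{Y'(s\sqrt E)}{\sqrt{1-s^2}}\,ds .
\]
The integral is even in $\sqrt E$, so $\phi$ is smooth and positive up to $\eta=1$.

Let $\chi$ be an even cutoff near $\zeta=0$, and write $\chi(\zeta)(Y'(\zeta)-Y'(-\zeta))=2\zeta\,\Gamma(\zeta^2)$ with $\Gamma$ smooth. By \eqref{eq:abel} and \eqref{eq:data}, the function $\mathsf a-L(\phi/2)$ is the sum of a function smooth near $\eta=1$ and of
\[
\int_0^\infty\sqrt{(\zeta^2-E)_+}\ \zeta\,\Gamma(\zeta^2)\,d\zeta=\frac12\int_0^\infty\sqrt\tau\,\Gamma(E+\tau)\,d\tau .
\]
So it is smooth up to $\eta=1$.

Now take as a new variable the primitive of $\phi$ that vanishes at $1$. On some interval $(-\delta,0)$, the function $w=\pi(\mathsf a-L\psi)$ takes the form
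\[
w=U^{\varrho}+W,\qquad\varrho=\Big(\frac\psi\phi-\frac12\Big)\mathbf 1_{(-\delta,0)},
\]
where $W$ extends smoothly across $0$.

\smallskip\noindent
\textbf{Step 3: The end $\eta=1$.}
Extend $W'$ to $\C^+$ near $0$, by a Taylor polynomial in $\im z$, so that $\bar\partial W'=O((\im z)^3)$. Set
\[
F(z)=W'(z)-\int\frac{\varrho(y)}{z-y}\,dy,\qquad S=\sinh^2F .
\]
The function $S$ is a smooth analogue of the analytic combinations of exponentials used in \cite{BGG17}. By Lemma~\ref{lem:local}, it is continuous up to the real axis in a punctured neighborhood of $0$. Its boundary values are real. On the right of $0$ we have $S\ge0$. On the left we have $F=w'+i\pi\varrho$, so
\[
S=-\sin^2(\pi\varrho)\in(-1,0]\ \text{ in the bands},\qquad S=-\cosh^2w'\le-1\ \text{ elsewhere}.
\]
In particular $S=-1$ at contact points.

Since $|\varrho|\le\frac12$, we have $|F(z)|\le\log(1/\im z)+C$. Hence $|S|\le C(\im z)^{-2}$, and $\bar\partial S$ is bounded. Extend $S$ to a punctured disc by reflection, and subtract the Cauchy transform of $\bar\partial S$, which is continuous on the full disc. The difference $S_0$ is holomorphic in the punctured disc, and $|S_0|\le C|\im z|^{-2}$. The mean value inequality for $|S_0|^{1/4}$ gives $|S_0|\le C|z|^{-2}$. So $S_0$ has a pole or a removable singularity at $0$.

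In the first case $|S|\to\infty$ at $0$. In the second case $S$ has a finite limit, which must be $0$, because $S\ge0$ on the right and $S\le0$ on the left. In both cases $S\ne-1$ near $0$.
\end{proof}

\begin{thebibliography}{BGG26}

\bibitem[Ble]{Ble} P.~Bleher, \emph{Lectures on random matrix models. The Riemann--Hilbert approach}, arXiv:0801.1858.

\bibitem[BGG17]{BGG17} A.~Borodin, V.~Gorin and A.~Guionnet, \emph{Gaussian asymptotics of discrete $\beta$-ensembles}, Publ. Math. Inst. Hautes \'Etudes Sci. 125 (2017).

\bibitem[BGG26]{BGG26} G.~Borot, V.~Gorin and A.~Guionnet, \emph{Macroscopic asymptotics in discrete beta-ensembles and random tilings}, arXiv:2601.16377.

\bibitem[BGK]{BGK} G.~Borot, A.~Guionnet and K.~K.~Kozlowski, \emph{Large-$N$ asymptotic expansion for mean field models with Coulomb gas interaction}, Int. Math. Res. Not. (2015), arXiv:1312.6664.

\bibitem[Car]{Car} L.~Carleson, \emph{A representation formula for the Dirichlet integral}, Math. Z. 73 (1960).

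\bibitem[CF]{CF} G.~Colombo and A.~Figalli, \emph{Generic regularity of equilibrium measures for the logarithmic potential with external fields}, arXiv:2412.15825.

\bibitem[DKM]{DKM} P.~Deift, T.~Kriecherbauer and K.~T.-R.~McLaughlin, \emph{New results on the equilibrium measure for logarithmic potentials in the presence of an external field}, J. Approx. Theory 95 (1998).

\bibitem[Fed]{Fed} H.~Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem[FRS]{FRS} A.~Figalli, X.~Ros-Oton and J.~Serra, \emph{Generic regularity of free boundaries for the obstacle problem}, Publ. Math. Inst. Hautes \'Etudes Sci. 132 (2020).

\bibitem[Gra]{Gra} T.~Grava, \emph{From the solution of the Tsarev system to the solution of the Whitham equations}, arXiv:nlin/0007016.

\bibitem[H\"or]{Hor} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, 1990.

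\bibitem[Hu]{Hu} Y.~Hu, \emph{Generic regularity for the classical obstacle problem in dimension six}, arXiv:2612.20733.

\bibitem[HSY]{HSY} B.~R.~Hunt, T.~Sauer and J.~A.~Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem[Kui]{Kui} A.~B.~J.~Kuijlaars, \emph{On the finite-gap ansatz in the continuum limit of the Toda lattice}, Duke Math. J. 104 (2000).

\bibitem[KM]{KM} A.~B.~J.~Kuijlaars and K.~T.-R.~McLaughlin, \emph{Generic behavior of the density of states in random matrix theory and equilibrium problems in the presence of real analytic external fields}, Comm. Pure Appl. Math. 53 (2000).

\bibitem[LL]{LL} P.~D.~Lax and C.~D.~Levermore, \emph{The small dispersion limit of the Korteweg--de Vries equation I, II, III}, Comm. Pure Appl. Math. 36 (1983).

\bibitem[MOR]{MOR} A.~Mart\'inez-Finkelshtein, R.~Orive and E.~A.~Rakhmanov, \emph{Phase transitions and equilibrium measures in random matrix models}, Comm. Math. Phys. 333 (2015).

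\bibitem[ST]{ST} E.~B.~Saff and V.~Totik, \emph{Logarithmic Potentials with External Fields}, Springer, 1997.

\bibitem[Sma]{Sma} S.~Smale, \emph{An infinite dimensional version of Sard's theorem}, Amer. J. Math. 87 (1965).

\end{thebibliography}

\end{document}
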